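\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hel}{\mathsf{d}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\title[Invariant measures for stochastic Vlasov-Poisson-Fokker-Planck]{Invariant measures for the stochastic\\ Vlasov-Poisson-Fokker-Planck system in dimension three}
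\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the repulsive Vlasov-Poisson-Fokker-Planck system on the three-dimensional torus, forced by an electric field that is white in time. Neither the data, nor the noise, nor the interaction is assumed small. We prove a uniform-in-time moment bound on a weighted sup norm of the solution, and deduce that invariant measures exist for every sufficiently regular noise. When all potential modes are forced, the invariant measure is unique and exponentially mixing. The main step is a regularization result whose hypotheses involve only supercritical quantities. It relies on compensated integrability and on the sign of the Coulomb force.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the long-time statistics of a plasma stirred by a random electric field. The model is
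\begin{equation}\label{VPFP}
\begin{gathered}
\dd f+v\cdot\nabla_xf\,\dd t+E\cdot\nabla_vf\,\dd t+\lambda\nabla_vf\odot\dd W_t=\big(\Delta_vf+\dv_v(vf)\big)\dd t,\\
E=E[\rho]:=\nabla\Delta^{-1}\Big(\rho-\int_{\T^3}\rho\Big),\qquad\rho=\int_{\R^3}f\,\dd v,
\end{gathered}
\end{equation}
where $x\in\T^3=\R^3/\Z^3$, $v\in\R^3$, $\lambda\in\R$, and $\odot$ is a scalar product in the Stratonovich sense.

\medskip
\paragraph{\textbf{Self-consistent force term}}
De Moor, Rodrigues and Vovelle \cite{DRV} treated the linear equation obtained by deleting $E$. For small $|\lambda|$ they proved that it has a unique invariant measure of given mass, and that this measure is exponentially mixing. They observed that a more realistic force would also depend on the density, and considered the corresponding nonlinear problem to be out of reach. Later, Bedrossian and Papathanasiou \cite{BP} constructed local strong solutions of \eqref{VPFP}.

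Without noise, global regularity in $\R^3$ is due to Bouchut \cite{Bou} and convergence to equilibrium to Bouchut and Dolbeault \cite{BD}. Exponential rates were obtained in perturbative regimes in \cite{HJ,HT}. For first-order McKean-Vlasov equations with common noise, unique ergodicity is proved in \cite{DTM,GGM} under conditions on the sizes of the parameters. We know of no earlier result on invariant measures, or on bounds uniform in time, for \eqref{VPFP} in dimension three.

\medskip
\paragraph{\textbf{Time-white noise}}
We take $W_t(x)=\sum_jF_j(x)\beta_j(t)$, with independent Brownian motions $\beta_j$ and
\begin{equation}\label{H1}
\sum_j\|F_j\|_{H^4(\T^3;\R^3)}^2<\infty.
\end{equation}
For uniqueness we also assume that all potential modes are forced. Precisely, there are $C,q\ge0$ such that, for $N\geq1$, every gradient $H$ of a real trigonometric polynomial with frequencies $|k|\le N$ can be written
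\begin{equation}\label{H2}
H=\sum_jc_jF_j\quad\text{with}\quad\|c\|_{\ell^2}\le CN^q\|H\|_{L^2}.
\end{equation}
An example is the family $|k|^{-7}k\cos(2\pi k\cdot x)$, $|k|^{-7}k\sin(2\pi k\cdot x)$, $k\in\Z^3\setminus\{0\}$.

\medskip
\paragraph{\textbf{Solving \eqref{VPFP} in weighted spaces}}
Fix $m\ge40$, write $\br v=(1+|v|^2)^{1/2}$, and set
$$
K(f)=2+\|\br v^mf\|_{L^\infty},\qquad X=\Big\{f\ge0\,;\ \iint f=1,\ K(f)<\infty\Big\}.
$$
We equip $X$ with the $L^1$ distance. Solutions are defined path by path in Section~\ref{s:prelim}. The first result is a preliminary to the other two.

\begin{theorem}\label{t:cauchy}
Assume \eqref{H1} and let $\lambda\in\R$. For every $f_{\rm in}\in X$, system \eqref{VPFP} has a unique global solution. It is adapted, its paths are continuous in $L^1$ with $K(f)$ locally bounded, and it defines a Markov process on $X$.
\end{theorem}

\paragraph{\textbf{Large-time behavior}}
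Our main results are the following.

\begin{theorem}\label{t:bound}
Assume \eqref{H1} and let $\lambda\in\R$. There are $\alpha\in(0,1)$ and $C$ such that, for all $f_{\rm in}\in X$ and $t\ge0$,
\begin{equation}\label{mainbound}
\E\,K(f(t))^\alpha\le C\big(1+e^{-t}K(f_{\rm in})^C\big).
\end{equation}
System \eqref{VPFP} has an invariant probability measure on $X$, and every such measure $\nu$ satisfies $\int K^\alpha\dd\nu\le C$.
\end{theorem}

\begin{theorem}\label{t:mix}
Assume \eqref{H1}, \eqref{H2} and $\lambda\ne0$. Then the invariant measure $\nu$ is unique, and there are $C,\kappa>0$ such that
$$
\Big|\E\Psi(f(t))-\int_X\Psi\,\dd\nu\Big|\le Ce^{-\kappa t}K(f_{\rm in})^\alpha
$$
for all $f_{\rm in}\in X$, $t\geq0$ and all $1$-Lipschitz functions $\Psi\colon X\to\R$.
\end{theorem}

The heart of the matter is \eqref{mainbound}. Friction contracts volumes, so the maximum principle only gives $\|f(t)\|_\infty\le e^{3t}\|f_{\rm in}\|_\infty$. The noise prevents the free energy from decaying. Moreover, energy and entropy are supercritical. Indeed, a cluster of size $r$, mass $r$ and unit speed is strongly deflected by its own field, although its energy and entropy vanish as $r\to0$.

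We proceed as follows. From time to time the noise stays small for a fixed duration. This brings $f$ close to the Maxwellian in $L^1$, however large $\|f\|_\infty$ is. We show that from then on, under a noise of typical size, the mass of $f$ above the level $e^{4k}$ is at most $e^{-Ak}$ after $k$ units of time, where $A$ can be made as large as we wish. The spikes of $f$ are therefore destroyed much faster than they are created. Mixing then follows from a coupling in which a growing number of modes of the field is controlled.

\medskip
\paragraph{\textbf{Further comments}}
Several tools are borrowed. Lemma~\ref{l:CI} is a variant of Serre's compensated integrability \cite{Se1}, and follows his Monge-Amp\`ere argument. Serre also saw that repulsive forces are compatible with it \cite{Se2}. For the deterministic Vlasov-Poisson system, Wang \cite{Wa1,Wa2} derived from it the bound $\rho\in L^2_{t,x}$ and versions with velocity weights, and Katriadakis \cite{Ka} applied it to subsets of the support. These works use the conservation of $\|f\|_\infty$, which is the quantity we have to bound. The two-particle functional in Proposition~\ref{p:energy} is an interaction Morawetz functional \cite{CKSTT}. The pathwise formulation is that of Doss and Sussmann \cite{Do,Su}. The control of low modes goes back to \cite{EMS,Ha}, and we use it in the form of \cite{BKS}, with repeated attempts as in \cite{KS}. The main new ingredient is Proposition~\ref{p:step}, together with its iteration.

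A positive constant in front of $E$ would only change the constants, but the repulsive sign is essential to our proof. The exponents $\alpha$ and $\kappa$ are not explicit. We do not decide whether finitely many forced modes suffice for uniqueness.

\medskip
\paragraph{\textbf{Plan of the paper}}
Section~\ref{s:cauchy} contains the basic estimates and the proof of Theorem~\ref{t:cauchy}. Section~\ref{s:reg} contains the regularization results, which are deterministic. Theorems~\ref{t:bound} and~\ref{t:mix} are proved in Section~\ref{s:inv}. Three lemmas on the linear equation are proved in Appendix~\ref{app}.

\section{Existence and uniqueness of solutions}\label{s:cauchy}

\subsection{Preliminaries}\label{s:prelim}
Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $m$, $\lambda$ and $(F_j)$, and may change from line to line.

\medskip
\noindent\textbf{Pathwise form.} Put $\omega=\lambda W$ and
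$$
\xi_n=2+\sup_{n\le s<t\le n+1}\frac{\|\omega(t)-\omega(s)\|_{C^2}}{|t-s|^{2/5}}.
$$
Since $H^4\subset C^2$, standard facts on Gaussian measures show that the $\xi_n$ have moments of all orders and that $\PP(\xi_n\le2+\eta)>0$ for all $\eta>0$. They are independent and identically distributed.

A \emph{splitting} on a time interval is a decomposition $\omega=Z+\bar\omega$, where $Z$ is continuous and $\bar\omega$ is Lipschitz in time, both with values in $C^2$. Let $\Phi=\partial_t\bar\omega$. In the variable $u=v-Z(t,x)$, the kinetic equation in a field $E$ becomes
\begin{equation}\label{lin}
\begin{gathered}
\cL k:=\partial_tk+\dv_x\big((u+Z)k\big)+\dv_u\big((E+B)k\big)-\Delta_uk=0,\\
B=\Phi-(\mathrm{Id}+DZ)(u+Z).
\end{gathered}
\end{equation}
We use the same letter for a function of $v$ and the corresponding function of $u$. Equation \eqref{lin} does not depend on the splitting, since two splittings are related by a locally Lipschitz change of variables.

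A \emph{solution} of \eqref{VPFP} is a weakly continuous curve in $X$, with $K(f)$ locally bounded, that solves \eqref{lin} with $E=E[\rho]$ in the sense of distributions. It\^o's formula for $\iint f\,\varphi(x,u+\omega(t,x))\,\dd x\,\dd u$, with the splitting $Z=\omega$, shows that an adapted solution is a weak solution of the Stratonovich equation.

On $[n,n+1]$, let $\bar\omega$ be the piecewise linear interpolation of $\omega$ with step $\delta$, where $1/\delta\in\N$. Then $Z$ vanishes at integer times and
\begin{equation}\label{split}
\|Z\|_{C^2}\le2\xi_n\delta^{2/5},\qquad\|\Phi\|_\infty\le\xi_n\delta^{-3/5}.
\end{equation}
The \emph{standard splitting} uses the largest $\delta$ with $2\xi_n\delta^{2/5}\le\eps_0$, where $\eps_0\le1/10$ is an absolute constant fixed in Proposition~\ref{p:energy}. It is the one we use by default. It satisfies
\begin{equation}\label{friction}
\|\Phi\|_\infty\le C\xi_n^{5/2},\qquad u\cdot B\le-\tfrac34|u|^2+(1+\|\Phi\|_\infty)|u|.
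\end{equation}

\noindent\textbf{The linear equation.} Let $E\in L^\infty_tW^{1,4}_x$, which is the case for $E[\rho]$ when $\rho$ is bounded. The drift in \eqref{lin} is locally in $W^{1,4}$, grows linearly and has divergence $-3$. We may therefore use the DiPerna-Lions theory \cite{DL,LBL,Fi}, with Lemma~\ref{l:barrier} below as an a priori bound. For each datum $k(s)\ge0$ with $K(k(s))<\infty$, there is a unique solution $k(t)=S(t,s)k(s)$ with $K$ locally bounded. It is continuous in $L^1$, satisfies $\nabla_uk\in L^2$, and is renormalized:
\begin{equation}\label{renorm}
\cL\beta(k)=-\beta''(k)|\nabla_uk|^2+3\big(k\beta'(k)-\beta(k)\big).
\end{equation}
The operator $S(t,s)$ is given by the transition kernel of
\begin{equation}\label{SDE}
\dd x_t=(u_t+Z)\,\dd t,\qquad\dd u_t=(E+B)\,\dd t+\sqrt2\,\dd\hat B_t,
\end{equation}
where $\hat B$ is an auxiliary Brownian motion. The comparison principle holds, and $Le^{3t}$ is a solution for each constant $L$. In particular $\iint(k(t)-Le^{3t})_+$ is nonincreasing. We write $\rho_k=\int k\,\dd u$, $J_k=\int ku\,\dd u$ and $E_k=E[\rho_k]$.

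\begin{lemma}\label{l:barrier}
Let $k$ solve \eqref{lin} on $[0,1]$. Put $M=1+\|k(0)\|_\infty$ and $D=\xi_0^{5/2}+\int_0^1\|E\|_\infty\dd t$. Then
$$
K(k(1))\le\tfrac12K(k(0))+CMD^m,\qquad\sup_tK(k(t))\le CK(k(0))+CMD^m.
$$
The second bound also holds on shorter intervals.
\end{lemma}

For probability densities let $\hel(k,k')=\|\sqrt k-\sqrt{k'}\|_2$ be the Hellinger distance. By the Cauchy-Schwarz inequality,
\begin{equation}\label{hel}
\hel^2\le\|k-k'\|_1\le2\hel,\qquad\|\rho_k-\rho_{k'}\|_2\le C\big(K(k)+K(k')\big)^{1/2}\hel.
\end{equation}

\begin{lemma}\label{l:stab}
If probability densities $k,k'$ solve \eqref{lin} with the same noise and with fields $E,E'$, then
$$
\hel(k(t),k'(t))\le\hel(k(s),k'(s))+\Big(\int_s^t\|\rho_{k'}\|_\infty\|E-E'\|_2^2\Big)^{1/2}.
$$
\end{lemma}

\begin{lemma}\label{l:doeblin}
For each $R$ there is $p>0$ with the following property. If $\xi_0\le3$ and $\|E\|_\infty\le R$ on $[0,1]$, then the laws at time $1$ of \eqref{SDE}, started from two points with speeds at most $R$, can be coupled so as to agree with probability at least $p$.
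\end{lemma}

\noindent\textbf{The Coulomb kernel.} We have $E[\rho]=\mathcal K*\rho$, where $\mathcal K$ is odd and $\mathcal K(x)=x/(4\pi|x|^3)+O(|x|)$ on the unit cell. For $\rho\ge0$ let $\cV(\rho)=\iint\rho(x)\rho(y)|x-y|^{-1}\dd x\,\dd y$, with the distance of the torus. Then $\cV(\rho)$ is comparable to $\|E[\rho]\|_2^2+\|\rho\|_1^2$, and $\cV(\rho)\le C\|\rho\|_{6/5}^2$. For a vector field $b$,
\begin{equation}\label{sym}
\int\rho E[\rho]\cdot b=\frac12\iint\rho(x)\rho(y)\,\mathcal K(x-y)\cdot(b(x)-b(y)).
\end{equation}
This is $O(\|Db\|_\infty\cV(\rho))$. It is at least $-C\cV(\rho)$ if $b=\nabla\Theta$ with $|\nabla\Theta|\le C$ and $D^2\Theta\ge-C$. Finally, splitting the velocity integral at a suitable radius gives
\begin{equation}\label{119}
\int\rho_k^{11/9}\le C\Big(\iint k^{4/3}\Big)^{2/3}\Big(\iint k|v|^2\Big)^{1/3}.
\end{equation}

\subsection{Compensated integrability}
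For a function $k\ge0$ of the velocity, set
$$
\cN[k]=\sup_{s>0}s^{4/3}|\{k>s\}|^2.
$$
This quantity is invariant under translations, so it does not depend on the splitting. We shall use three inequalities:
\begin{align}
\int k\wedge s&\le3s^{1/3}\cN[k]^{1/2},\label{N1}\\
\int k^{4/3}&\le C\Big(\int|\nabla k^{2/3}|^2\Big)^{3/5}\cN[k]^{2/5},\label{N2}\\
\cN[k]&\le C\Big(\det\int k\,(1,w)\otimes(1,w)\,\dd w\Big)^{1/3}.\label{N3}
\end{align}
The first is the layer-cake formula. For the second, write $\int k^{4/3}\le Cs^{2/3}\cN[k]^{1/2}+s^{-8/3}\int k^4$, apply Sobolev's inequality to $k^{2/3}$, and optimize in $s$. For the third, let $O=\{k>s\}$ and let $\Sigma_O$ be the covariance matrix of the uniform law on $O$. The determinant is at least $s^4|O|^4\det\Sigma_O$. Moreover $\det\Sigma_O\ge c|O|^2$, by affine invariance and Chebyshev's inequality.

\begin{lemma}\label{l:CI}
Let $I$ be an interval of length at most $1$, and let $b\in C(I;C^2(\T^3;\R^3))$ satisfy $|Db|,|D^2b|\le1$. Let $G(t,x,w)\ge0$ have bounded moments $r=\int G\,\dd w$, $j=\int Gw\,\dd w$, $P=\int Gw\otimes w\,\dd w$. Assume that
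$$
\partial_tr+\dv(j+rb)=\sigma_0,\qquad\partial_tj_i+\dv(P_i+j_ib)=\sigma_{1,i}+\iota\,rE_i[r],
$$
with $\iota\in\{0,1\}$ and $\sigma_0,\sigma_1\in L^1(I\times\T^3)$. Then $\int_I\int\cN[G]\le C\Gamma_0^{1/3}\Gamma_1$, where
$$
\Gamma_0=\sup_I\|r\|_1+\|\sigma_0\|_1,\qquad\Gamma_1=\sup_I\|j\|_1+\int_I\int\Tr P+\|\sigma_1\|_1+\iota\int_I\cV(r).
$$
\end{lemma}

\begin{proof}
Let $\eta>0$ be smooth on $\T^4$, with mean $\varkappa$, and let $\Sigma=\mathrm{diag}(\varkappa,1,1,1)$. Since $\det\Sigma$ is the mean of $\eta$, a theorem of Li \cite{Li} (see also \cite{CL}) provides $\vartheta\in C^\infty(\T^4)$ with
$$
\Sigma+D^2\vartheta>0,\qquad\det(\Sigma+D^2\vartheta)=\eta.
$$
Periodicity and convexity along coordinate lines give $|\partial_t\vartheta|\le\varkappa$ and $|\partial_i\vartheta|\le1$ for $i=1,2,3$.

Let $D_t=\partial_t+b\cdot\nabla$, and let $Y$ solve $D_tY=0$ with $Y=\mathrm{id}$ at the left end of $I$. The maps $Y(t)$ are diffeomorphisms of $\T^3$, and $DY$, $DY^{-1}$, $D^2Y$ are bounded by an absolute constant. Put $\Theta(t,x)=\vartheta(t,Y(t,x))$. With the derivatives of $\vartheta$ evaluated at $(t,Y)$, we have
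$$
D_t\Theta=\partial_t\vartheta,\qquad D_t\nabla\Theta=\nabla D_t\Theta-Db^{\,T}\nabla\Theta,\qquad D^2\Theta=DY^TD_y^2\vartheta\,DY+\nabla_y\vartheta\cdot D^2Y.
$$
In particular $|\nabla\Theta|\le C$ and $D^2\Theta\ge-C$. With $p=(1,DY\,w)$, we obtain
\begin{align*}
\frac{\dd}{\dd t}\int(rD_t\Theta+j\cdot\nabla\Theta)={}&\iint G\,D^2\vartheta(p,p)+O\Big(\int|j|+\Tr P\Big)\\
&+\int\big(\sigma_0D_t\Theta+\sigma_1\cdot\nabla\Theta+\iota\,rE[r]\cdot\nabla\Theta\big).
\end{align*}
By \eqref{sym}, the Coulomb term is at least $-C\iota\cV(r)$. Integrating in time and adding $G\,\Sigma(p,p)$, we get
$$
\int_I\iint G\,(\Sigma+D^2\vartheta)(p,p)\le C(\varkappa\Gamma_0+\Gamma_1).
$$
For nonnegative symmetric $4\times4$ matrices, $\Tr(AH)\ge4(\det A\det H)^{1/4}$. By \eqref{N3}, the left-hand side is thus at least $c\int_I\int\cN[G]^{3/4}\eta(t,Y)^{1/4}$. Now take the supremum over all $\eta$ of mean $\varkappa$. By the duality of $L^{4/3}$ and $L^4$,
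$$
\varkappa^{1/4}\Big(\int_I\int\cN[G]\Big)^{3/4}\le C(\varkappa\Gamma_0+\Gamma_1).
$$
It remains to choose $\varkappa=\Gamma_1/\Gamma_0$.
\end{proof}

\begin{lemma}\label{l:smooth}
If $k\ge0$ solves \eqref{lin} and $0<t-t_0\le1$, then
$$
\iint k(t)^{4/3}\le C(t-t_0)^{-5/2}\int_{t_0}^t\int\cN[k].
$$
\end{lemma}

\begin{proof}
Take $t_0=0$ and put $y=e^{-t}\iint k^{4/3}$. By \eqref{renorm}, $-y'=e^{-t}\iint|\nabla_uk^{2/3}|^2$. By \eqref{N2} and Young's inequality, $y\le-\frac25ty'+Ct^{-3/2}\int\cN[k]$. This reads $(t^{5/2}y)'\le C\int\cN[k]$.
\end{proof}

\subsection{Energy estimate}
Let $\cE(f)=2+\frac12\iint|v|^2f+\frac12\|E[\rho]\|_2^2$, and note that $\cE\le CK^2$. Along a solution we write $\cE_n$, $K_n$ and $M_n$ for the values of $\cE$, $K$ and $2+\|f\|_\infty$ at time $n$.

\begin{proposition}\label{p:energy}
A solution on $[0,1]$ satisfies
\begin{gather}
\sup_{[0,1]}\cE(f)+\int_0^1\int\cN[f]+\sup_{[1/2,1]}\iint f^{4/3}\le C(\cE_0+\xi_0^5),\label{E1}\\
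\cE_1\le\tfrac34\cE_0+C\xi_0^5.\label{E2}
\end{gather}
\end{proposition}

\begin{proof}
Put $\cE_*=\cE_0+\xi_0^5$. Let $\tilde\cE$ be the energy with $|u|^2$ in place of $|v|^2$. It is comparable to $\cE$ and equal to it at integer times. For every solution $k$ of \eqref{lin}, the continuity equation gives
\begin{equation}\label{pot}
\frac12\frac{\dd}{\dd t}\|E_k\|_2^2=-\int E_k\cdot(J_k+\rho_kZ).
\end{equation}
With \eqref{friction} and \eqref{sym}, this yields
\begin{equation}\label{dE}
\frac{\dd\tilde\cE}{\dd t}=\iint f\,u\cdot B+3-\int\rho E\cdot Z\le-\frac12\iint f|u|^2+C\eps_0\tilde\cE+C\xi_0^5.
\end{equation}
Hence $\cE\le C\cE_*$ on $[0,1]$. Lemma~\ref{l:CI} with $G=f$, $b=Z$, $\iota=1$, $\sigma_0=0$, $\sigma_1=\int fB\,\dd u$, followed by Lemma~\ref{l:smooth}, gives \eqref{E1}.

Friction acts only on the kinetic energy, so for \eqref{E2} we must show that the potential energy is smaller on average. Let $\zeta$ be an even function on $\T^3$, smooth away from $0$ and equal to $|x|$ for $|x|\le1/4$. The derivative of $\int J_f\cdot(\nabla\zeta*\rho)$ is
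$$
\frac12\int f(x,u)f(x',u')\,D^2\zeta(x-x')\big(u-u',\,u-u'+Z(x)-Z(x')\big)+\int\Big(\rho E+\int fB\,\dd u\Big)\cdot(\nabla\zeta*\rho).
$$
Since $D^2\zeta\ge-C$ and $|D^2\zeta(x)|\le C/|x|$, it follows that $\int_0^1\int\rho E\cdot(\nabla\zeta*\rho)\le C\cE_*$. Next, $\rho E=E+\dv(E\otimes E)-\frac12\nabla|E|^2$. So for each $y$, with $n=(x-y)/|x-y|$,
$$
\int\rho E\cdot\nabla\zeta(x-y)\,\dd x\ge\int_{|x-y|<1/4}\frac{(E\cdot n)^2}{|x-y|}\,\dd x-C\cE_*.
$$
Let $\mathfrak m(y,r)$ be the mass of $\rho$ in the ball $B(y,r)$. By Gauss' theorem, $\mathfrak m^2\le Cr^2\int_{\partial B(y,r)}(E\cdot n)^2+Cr^6$. Therefore
$$
\int_0^1\int\rho(y)\int_0^{1/4}\mathfrak m(y,r)^2r^{-3}\,\dd r\,\dd y\,\dd t\le C\cE_*.
$$
On the other hand, Young's convolution inequality for the pairs with $|x-y|<r_0$ gives
$$
\cV(\rho)\le Cr_0^{1/11}\|\rho\|_{11/9}^2+4+\int\rho(y)\int_{r_0}^{1/4}\mathfrak m(y,r)r^{-2}\,\dd r\,\dd y.
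$$
For $r_0=\cE_*^{-18}$, the first term is bounded on $[1/2,1]$, by \eqref{119} and \eqref{E1}. The Cauchy-Schwarz inequality then gives $\int_{1/2}^1\|E\|_2^2\le C(\cE_*\log\cE_*)^{1/2}$.

On $[1/2,1]$ we substitute $\frac12\iint f|u|^2=\tilde\cE-2-\frac12\|E\|_2^2$ in \eqref{dE}. We find
$$
\cE_1\le e^{-1/2+C\eps_0}\cE_0+C(\cE_*\log\cE_*)^{1/2}+C\xi_0^5.
$$
We fix $\eps_0$ so that $e^{-1/2+C\eps_0}\le2/3$, and \eqref{E2} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cauchy}}

\begin{proposition}\label{p:K}
A solution on $[0,1]$ satisfies
\begin{equation}\label{K}
K_1\le\tfrac34K_0+(M_0\xi_0\cE_0)^C,\qquad\sup_{[0,1]}K(f)\le(K_0\xi_0)^C.
\end{equation}
The second bound also holds on shorter intervals.
\end{proposition}

\begin{proof}
Here $\lesssim$ hides a power of $M_0\xi_0\cE_0$. Put $Q=\sup_tK(f)^{1/m}$, and let $D$ be as in Lemma~\ref{l:barrier}. Splitting velocity integrals at a suitable radius, and using $m\ge40$, we get
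$$
\|\rho\|_\infty\lesssim Q^3,\qquad\iint f\br u^4\lesssim Q^{2m/(m-5)}\le Q^{16/7}.
$$
Apply Lemma~\ref{l:CI} to $G=f\br u^2$, with $b=Z$ and $\iota=0$. The sources are $\int f\,((E+B)\cdot\nabla\varphi+\Delta\varphi)\,\dd u$ for $\varphi=\br u^2$ and $\varphi=u\br u^2$. Thus $\Gamma_0\lesssim D$ and $\Gamma_1\lesssim D+Q^{16/7}$.

For all $R,s>0$ we have $|\{|u|>R,\ f>s\}|\le\cN[G]^{1/2}(sR^2)^{-2/3}$. Integrating in $s$ gives $\rho\lesssim R^3+R^{-4/3}\cN[G]^{1/2}$, hence $\rho^{26/9}\lesssim\cN[G]$. Splitting the Coulomb kernel gives $\|E\|_\infty\le C(\int\rho^{26/9})^{1/3}\|\rho\|_\infty^{1/27}$. Altogether,
$$
D\lesssim\big(D^{1/3}(D+Q^{16/7})\big)^{1/3}Q^{1/9},\qquad\text{so that}\qquad D\lesssim Q^{55/56}.
$$
By Lemma~\ref{l:barrier} and Young's inequality, $Q^m\le CK_0+(M_0\xi_0\cE_0)^C$. A second use of the same two facts gives the bound on $K_1$.
\end{proof}

We now prove Theorem~\ref{t:cauchy}. Let $f^{0}=f_{\rm in}$, and let $f^{i+1}$ solve \eqref{lin} in the field of $f^i$, with datum $f_{\rm in}$. By Lemma~\ref{l:barrier}, $K(f^i)$ is bounded uniformly in $i$ on an interval whose length depends only on $K(f_{\rm in})$ and $\xi_0$. By Lemma~\ref{l:stab} and \eqref{hel}, the iteration is a contraction for $\sup_t\hel$ on a possibly shorter interval. The same estimate gives uniqueness. The solution is global by Proposition~\ref{p:K}. By construction $f(t)$ is a measurable function of $f_{\rm in}$ and $\omega|_{[0,t]}$. The Markov property follows from uniqueness and the independence of the increments of $\omega$.\qed

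\section{Regularization and decay}\label{s:reg}

\subsection{Heuristics}
A cluster of mass $\mu$ and unit velocity spread feels its own field once its height exceeds $\mu^{-2}$. Above this height we use the sign of the Coulomb force. Below it we treat the field as a perturbation. On the torus, the first argument costs the kinetic energy of the cluster, which a few fast particles can make large. We therefore follow two quantities together: the mass of the spikes and the energy of the fast particles. For the latter we set
$$
T_\mu(f)=\frac12\iint(|v|-\mu^{-1/100})_+^2\,f,\qquad0<\mu<1.
$$
Note that $T_\mu(f)$ decreases when $\mu$ decreases.

\subsection{Decay of the spikes in one unit of time}

\begin{proposition}\label{p:step}
Let $c_1=1/1000$. There are constants $\theta,C$ with the following property. Let $f$ be a solution on $[0,1]$ and $L\ge1$. Let $\Lambda\geq2$ be an upper bound for $L$, $\xi_0$, $\sup_t\cE(f)$ and $\sup_t\|f\|_{4/3}$. Assume
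$$
\iint(f(0)-L)_+\le\mu\le\Lambda^{-\theta},\qquad T:=T_\mu(f(0))\le1.
$$
Then
\begin{gather}
T_\mu(f(1))\le e^{-1}T+\mu^{c_1},\label{step1}\\
\iint\big(f(1)-e^3(L+1)\big)_+\le C(T+\mu^{c_1})^{1/5}\mu\log(1/\mu).\label{step2}
\end{gather}
\end{proposition}

No norm of $f$ stronger than $L^{4/3}$ appears in this statement.

\begin{proof}
We write $\oo$ for any quantity bounded in absolute value by $C\Lambda^C\mu^{1/600}$. If $\theta$ is large, each of the finitely many such quantities below is at most $\mu^{c_1}$. Put $\tau=T+\mu^{c_1}\le2$.

Write $f=a+g$, where $a$ and $g$ solve \eqref{lin} in the field $E$ of $f$, with data $f(0)\wedge L$ and $(f(0)-L)_+$. Then $0\le a\le f\wedge e^3L$, $g\ge0$, and $g$ has mass at most $\mu$. Inequalities \eqref{119}, \eqref{N1} and \eqref{E1}, with interpolation and Sobolev's inequality, give
\begin{equation}\label{prelim}
\|\rho_g\|_{L^\infty_tL^{6/5}_x}+\|E_g\|_{L^\infty_tL^2_x}\le\Lambda^C\mu^{1/12},\qquad\|\rho_a\|_{L^2_{t,x}}+\|E_a\|_{L^2_tL^6_x}\le\Lambda^C.
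\end{equation}

\emph{Step 1: fast particles.} Let $R=\mu^{-1/100}$ and $\psi(u)=\frac12(|u|-R)_+^2$. Define
$$
\mathcal T=\frac12\iint g|u|^2+\iint a\psi,\qquad J^\sharp=\int a\nabla\psi\,\dd u.
$$
We have $\iint g|u|\le\Lambda^C\mu^{1/2}$ and $\iint_{|u|>R}a|u|\le\Lambda^C/R$. By \eqref{friction},
$$
\frac{\dd\mathcal T}{\dd t}\le-\mathcal T+\oo+\int E\cdot(J_g+J^\sharp).
$$
The last term involves the interaction of $g$ with itself, which we cannot estimate directly. We use instead the identity
$$
E\cdot(J_g+J^\sharp)=(E\cdot J_f-E_a\cdot J_a)+E_a\cdot J^\sharp-E_g\cdot(J_a-J^\sharp).
$$
By \eqref{pot}, the first bracket has integral
$$
-\frac12\frac{\dd}{\dd t}\big(\|E\|_2^2-\|E_a\|_2^2\big)-\int(\rho E-\rho_aE_a)\cdot Z.
$$
Both $\|E\|_2^2-\|E_a\|_2^2$ and the last integral are $O(\|\rho\|_{6/5}\|\rho_g\|_{6/5})=\oo$, by \eqref{sym}. Next, $\|J^\sharp\|_1\le\Lambda^C/R$, and $\|J^\sharp\|_{5/4}\le\Lambda^C$ because $a$ is bounded with bounded energy. So $\|J^\sharp\|_{6/5}\le\Lambda^CR^{-1/6}$, and $\int_0^1\int|E_a||J^\sharp|=\oo$ by \eqref{prelim}. Finally $|J_a-J^\sharp|\le R\rho_a$, so the third term is also $\oo$ in $L^1_{t,x}$.

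We conclude that $\mathcal T(t)\le e^{-t}\mathcal T(0)+\oo$. Moreover $\mathcal T(0)\le T+R\iint g(0)|v|=T+\oo$ and $T_\mu(f(1))\le\mathcal T(1)$. This proves \eqref{step1}, as well as
\begin{equation}\label{gen}
\sup_t\iint g|u|^2\le C\tau.
\end{equation}

\emph{Step 2: high levels.} Apply Lemma~\ref{l:CI} to $g$, with $b=Z$, $\iota=1$, $\sigma_0=0$ and $\sigma_1=\rho_gE_a+\int gB\,\dd u$. By \eqref{prelim} and \eqref{gen}, $\Gamma_1\le C\tau$. With Lemma~\ref{l:smooth}, this gives
\begin{equation}\label{high}
\int_0^1\int\cN[g]+\sup_{[1/2,1]}\iint g^{4/3}\le C\mu^{1/3}\tau.
\end{equation}
From now on we work on $[1/2,1]$. Put $s_*=\mu^{-2}$. By \eqref{high} and \eqref{N1}, for all $s>0$,
\begin{equation}\label{levels}
\sup_t\iint g\,\mathbf 1_{g>s}\le Cs^{-1/3}\mu^{1/3}\tau,\qquad\|\rho_{g\wedge s}\|_{L^2_{t,x}}\le Cs^{1/3}\mu^{1/6}\tau^{1/2}.
\end{equation}
In particular, the mass of $\{g>s_*\}$ is at most $C\tau\mu$.

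Decompose $g$ as $g\wedge s_*$ plus the sum of $(g\wedge2s-s)_+$ over $s=s_*,2s_*,4s_*,\dots$, and use $\|\cdot\|_{6/5}\le\|\cdot\|_1^{2/3}\|\cdot\|_2^{1/3}$ for each spatial density. In $L^2_tL^{6/5}_x$, the first piece contributes at most $C\mu^{2/3}(s_*^{1/3}\mu^{1/6})^{1/3}=C\mu^{1/2}$. The piece at level $s$ contributes at most $Cs^{-1/9}\mu^{5/18}$, and these terms also sum to $C\mu^{1/2}$. Hence
\begin{equation}\label{Eg}
\|E_g\|_{L^2_{t,x}}\le C\mu^{1/2}.
\end{equation}

\emph{Step 3: intermediate levels.} Fix $s\in[1,s_*]$. We claim that, in $[1/2,1]\times\T^3\times\R^3$,
\begin{equation}\label{claim}
s\,|\{g\ge s\}|\le C\tau^{1/5}\mu.
\end{equation}
We switch to the splitting with $1/\delta=\lceil\mu^{-1/2}\rceil$. By \eqref{split}, $\|Z\|_{C^2}\le2\Lambda\mu^{1/5}\le1$ and $\|\Phi\|_\infty\le2\Lambda\mu^{-3/10}$.

Let $\beta_0$ be smooth and nondecreasing, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Put $h=s\beta_0(g/s)^3$, so that $h\le2(g\wedge s)$. Apply \eqref{renorm} to $g$, first with the function that vanishes near $0$ and has second derivative $s^{-1}\mathbf 1_{[s/2,s]}$, and then with the function defining $h$. We obtain
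\begin{equation}\label{diss}
\iiint_{s/2<g<s}|\nabla_ug|^2\le Cs\mu,\qquad\|\cL h\|_{L^1}\le C\mu.
\end{equation}
Let $\mathsf a=E+B+u$ be the acceleration without the friction. Then $|\mathsf a-E|\le|\Phi|+C\|Z\|_{C^1}\br u$, whose integral against $h$ is at most $\Lambda^C\mu^{7/10}$. By \eqref{prelim}, \eqref{levels} and \eqref{Eg},
$$
\iint\rho_h|E_g|\le C\tau^{1/2}s^{1/3}\mu^{2/3},\qquad\iint\rho_h|E_a|\le\Lambda^C\mu^{2/3}(s^{1/3}\mu^{1/6})^{1/3}.
$$
Since $s\geq1$ and $\tau\ge\mu^{c_1}$, the function $\mathsf q=h(1+|\mathsf a|)+|\cL h|$ satisfies
\begin{equation}\label{q}
\|\mathsf q\|_{L^1}\le C\tau^{1/2}s^{1/3}\mu^{2/3}.
\end{equation}

We now localize in velocity cells that follow the friction. Let $\chi=\chi_0^3$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=1$ on $B(0,1)$ and $\chi_0=0$ outside $B(0,2)$. For $n\in\Z^3$ put $w=u-ne^{-t}$ and $G_n=h\chi(w)$. The cells $\{|w|\le1\}$ cover $\R^3$, and the cells $\{|w|\le2\}$ have bounded overlap. With $b=ne^{-t}+Z$, and for $\varphi=\chi$ or $\varphi=w\chi$,
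$$
\partial_t\int h\varphi\,\dd w+\dv_x\int h\varphi\,(w+b)\,\dd w=\int\Big(h\big((\mathsf a-w)\cdot\nabla\varphi+\Delta\varphi\big)+\varphi\,\cL h\Big)\dd w.
$$
So Lemma~\ref{l:CI} applies to $G_n$ with $\iota=0$, and the sources are bounded by $C\int_{|w|\le2}\mathsf q\,\dd w$, uniformly in $n$.

Divide $[1/2,1]$ into at most $1+\|\mathsf q\|_{L^1}/\mu$ intervals $I$, on each of which the integral of $\mathsf q$ is at most $\mu$. For such an interval, let $\mu_n$ be the mass of $G_n$ at its left end plus the integral of $\mathsf q$ over $\{t\in I,\ |w|\le2\}$. Then $\sum_n\mu_n\le C\mu$, and both $\Gamma_0$ and $\Gamma_1$ are at most $C\mu_n$. Hence $\sum_n\int_I\int\cN[G_n]\le C\mu^{4/3}$. Summing over $I$ and using \eqref{q}, we get
$$
\sum_n\int_{1/2}^1\int\cN[G_n]\le C\tau^{1/2}s^{1/3}\mu.
$$
By \eqref{diss}, we also have $\sum_n\iiint|\nabla_wG_n^{2/3}|^2\le Cs^{1/3}\mu$. Now \eqref{N2} and H\"older's inequality give
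$$
s^{4/3}|\{g\ge s\}|\le\sum_n\iiint G_n^{4/3}\le C\tau^{1/5}s^{1/3}\mu,
$$
which is \eqref{claim}.

\emph{Conclusion.} Sum \eqref{claim} over the dyadic levels $s\in[1,s_*]$ and add the mass of $\{g>s_*\}$. At some time $t_1\in[1/2,1]$ we then have $\iint(g(t_1)-1)_+\le C\tau^{1/5}\mu\log(1/\mu)$. Since $f\le Le^{3t}+g$ and $\iint(f-(L+1)e^{3t})_+$ is nonincreasing, \eqref{step2} follows.
\end{proof}

\subsection{Good times}
Let $\cM(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Fix $N_0\ge3$ such that $\PP(\xi_k\le N_0e^k\text{ for all }k\ge0)\ge1/2$. By Proposition~\ref{p:energy} there is a constant $R_1$ such that, if $\xi_n\le3$ for $0\le n<t$ and the integer $t$ is large in terms of $\cE_0$, then $\cE_t+\|f(t)\|_{4/3}\le R_1$.

We say that an integer $s\le t$ is \emph{$\eps$-good up to time $t$} if
\begin{gather}
\|\br v^2(f(s)-\cM)\|_1\le\eps,\qquad\cE_s+\|f(s)\|_{4/3}\le R_1,\label{good}\\
\xi_{s+k}\le N_0e^k\quad\text{for }0\le k<t-s.\notag
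\end{gather}

\begin{proposition}\label{p:front}
For every $A>0$ there is $\eps>0$ such that, if $s$ is $\eps$-good up to time $t$, then
$$
\iint\big(f(s+k)-e^{4k}\big)_+\le e^{-Ak}\qquad\text{for }0\le k\le t-s.
$$
\end{proposition}

\begin{proof}
We may assume that $A\ge\max(5\theta,2/c_1)$. Put $\mu_k=\eps e^{-Ak}$ and $T_k=T_{\mu_k}(f(s+k))$. We prove by induction that the integral is at most $\mu_k$. This holds for $k=0$ because $\cM\le1$. Note also that $T_0\le C\eps$.

We apply Proposition~\ref{p:step} on $[s+k,s+k+1]$ with $L=e^{4k}$. By Proposition~\ref{p:energy} and the bound $\frac{\dd}{\dd t}\iint f^{4/3}\le\iint f^{4/3}$, we can take $\Lambda=Ce^{5k}$. Thus $\mu_k\le\Lambda^{-\theta}$ if $\eps$ is small. The inequalities $T_{j+1}\le e^{-1}T_j+\mu_j^{c_1}$, $j<k$, give $T_k+\mu_k^{c_1}\le C\eps^{c_1}e^{-k}\leq1$. Since $e^3(L+1)\le e^{4(k+1)}$, the integral at step $k+1$ is at most
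$$
C\eps^{c_1/5}e^{-k/5}\big(\log(1/\eps)+Ak\big)\mu_k.
$$
If $\eps$ is small in terms of $A$, this is at most $e^{-A}\mu_k$ for all $k$.
\end{proof}

Once the spikes have very small mass, a De Giorgi iteration removes them.

\begin{lemma}\label{l:DG}
There is $\theta_1$ such that $\iint(f(0)-L)_+\le(K_0\xi_0)^{-\theta_1}$ implies $\|f(1)\|_\infty\le e^3(L+1)$.
\end{lemma}

\begin{proof}
Here $\lesssim$ hides a power of $K_0\xi_0$, so that $K(f)+\|E\|_\infty\lesssim1$ by \eqref{K}. Put $t_i=1-2^{-i}$ and $L_i=L+t_i$. Let $k$ solve \eqref{lin} from the datum $(f(t_i)-L_ie^{3t_i})_+$ at time $t_i$, and let $U_i\le1$ be its mass. Then $k\le f\le k+L_ie^{3t}$. Splitting at $|u|=U_i^{-1/12}$ gives $\iint k\br u^2\lesssim U_i^{5/6}$. Lemma~\ref{l:CI} with $\iota=0$ then gives $\iint\cN[k]\lesssim U_i^{7/6}$. By Lemma~\ref{l:smooth},
$$
U_{i+1}\le\iint\big(k(t_{i+1})-2^{-i-1}\big)_+\le2^{(i+1)/3}\iint k(t_{i+1})^{4/3}\lesssim8^iU_i^{7/6}.
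$$
Hence $U_i\to0$ if $\theta_1$ is large.
\end{proof}

\subsection{Relaxation under a weak noise}

\begin{proposition}\label{p:relax}
For all $R,\eps>0$ there are $t_0\in\N$ and $\eta\in(0,1)$ such that, if $\cE_0\le R$ and $\xi_n\le2+\eta$ for $0\le n<t_0$, then \eqref{good} holds at $s=t_0$.
\end{proposition}

\begin{proof}
The second condition in \eqref{good} holds for $t_0$ large. For the first, consider any sequence of solutions $f_n$ with $\cE_0\le R$, $t_0=n$ and $\eta=n^{-3}$. It suffices to show that $\|\br v^2(f_n(n)-\cM)\|_1\to0$.

We use the splitting $Z=\omega-\omega(0)$, for which $\Phi=0$ and $\|Z\|_{C^2}\le n^{-2}$. By Proposition~\ref{p:energy} and \eqref{119}, the quantities $\cE(f_n)$, $\|f_n\|_{4/3}$ and $\|\rho_n\|_{11/9}$ are bounded on $[1,n]$, uniformly in $n$. Put
$$
\mathcal F_n=\iint f_n\log\frac{f_n}{\cM(u)}+\frac12\|E_n\|_2^2\ge0,\qquad\mathcal J_n=\nabla_uf_n+uf_n.
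$$
By \eqref{renorm} and the identity in \eqref{dE}, $\mathcal F_n'=-\iint|\mathcal J_n|^2/f_n+O(n^{-2})$. Also $\mathcal F_n(1)$ is bounded. So there is a unit interval in $[1,n]$, which we translate to $(0,1)$, on which $\iiint|\mathcal J_n|^2/f_n\to0$. By the Gaussian logarithmic Sobolev inequality, $\iiint f_n\log(f_n/\rho_n\cM)\to0$. In particular $f_n-\rho_n\cM\to0$ in $L^1$.

We claim that $\rho_n\to1$ in measure. Let $\beta(r)=r/(1+r)$. The field $\mathcal Z_n=(Z,B+u)$ is divergence-free in $(x,u)$ and tends to $0$ locally uniformly. Equation \eqref{renorm} can be written
$$
(\partial_t+u\cdot\nabla_x+E_n\cdot\nabla_u)\beta(f_n)=\dv_u(\beta'(f_n)\mathcal J_n)-\beta''(f_n)\mathcal J_n\cdot(\mathcal J_n-uf_n)-\dv_{x,u}(\beta(f_n)\mathcal Z_n).
$$
Here $\beta'(f_n)\mathcal J_n$ and the middle term on the right tend to $0$ in $L^1_{\rm loc}$, while $\beta(f_n)-\beta(\rho_n\cM)\to0$ in $L^2$. Take a nonzero radial $\varphi\ge0$ in $C_c^\infty(\R^3)$ and set $\gamma(r)=\int\beta(r\cM)u_1^2\varphi\,\dd u$. The function $\gamma$ is bounded and strictly increasing, and $r\gamma'(r)$ is bounded. Testing against $u_1^2\varphi$ and $u_i\varphi$, and using parity, we get
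$$
\partial_t\gamma(\rho_n)=o(1),\qquad\nabla_x\gamma(\rho_n)=\rho_n\gamma'(\rho_n)E_n+o(1).
$$
Each $o(1)$ is the sum of a term tending to $0$ in $L^1_{t,x}$ and of first derivatives of terms tending to $0$ in $L^2_{t,x}$.

Thus $\nabla_{t,x}\gamma(\rho_n)$ is relatively compact in $W^{-1,p}$ for $1<p<4/3$. By Ne\v cas' inequality $\|\phi-\bar\phi\|_p\le C\|\nabla\phi\|_{W^{-1,p}}$, where $\bar\phi$ is the mean, $\gamma(\rho_n)$ is relatively compact in $L^p$. Along a subsequence, $\rho_n\to\rho$ almost everywhere, hence in $L^2_tL^{6/5}_x$, and $E_n\to E=E[\rho]$ in $L^2_{t,x}$. In the limit, $\nabla\gamma(\rho)=\rho\gamma'(\rho)E$. Multiplying by $E$, we find
$$
0\le\iint\rho\gamma'(\rho)|E|^2=-\iint(\rho-1)(\gamma(\rho)-\gamma(1))\le0.
$$
So $\rho=1$, and the claim follows.

By the bound in $L^{11/9}$, both $\iint\rho_n\log\rho_n$ and $\iint|E_n|^2$ tend to $0$. Hence the integral of $\mathcal F_n$ over the chosen interval tends to $0$. Since $\mathcal F_n'\le Cn^{-2}$, the value of $\mathcal F_n$ at the final time also tends to $0$. We conclude by the weighted Csisz\'ar-Kullback-Pinsker inequality \cite{BV}. For a probability density $k$ of entropy $H$ relative to $\cM$, it gives $\|\br u^2(k-\cM)\|_1\le C(H+\sqrt H)$. Returning from $u$ to $v$ is harmless since $Z\to0$.
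\end{proof}

\subsection{A pathwise bound}

\begin{proposition}\label{p:path}
There are positive constants $\delta\le1/20$, $\eps_*$, $r_0\geq8$ and $C_1$ with the following property. Let $t\in\N$, $r\in[r_0,t/4]$ and $b_n=r+\delta(t-n)$. Assume that $\log K_0\le\delta t$, and that
\begin{itemize}
\item[$(i)$] $\log\xi_n\le b_n$ for $0\le n<t$;
\item[$(ii)$] for every integer $n\in[b_0,t)$, the interval $[n-b_n/2,\,n-b_n/4]$ contains a time that is $\eps_*$-good up to time $t$.
\end{itemize}
Then $\log K_t\le C_1r$.
\end{proposition}

\begin{proof}
By \eqref{E2}, \eqref{K} and the maximum principle, we always have
\begin{equation}\label{crude}
\log K_n\le C\Big(n+\log K_0+\max_{k<n}\log\xi_k\Big).
\end{equation}
Since $e^{5\delta}<4/3$, \eqref{E2} and $(i)$ give $\cE_n\le Ce^{5b_n}$ for $n\le t$. We prove by induction that $\log K_n\le C_1b_n$. For $n\le\lceil b_0\rceil$ we have $b_n\ge b_0/2$, so this follows from \eqref{crude} if $C_1$ is large, independently of $\delta$.

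Let $\lceil b_0\rceil\le n<t$, and assume the bound up to $n$. Put $A=16\theta_1(C_1+1)$, and let $\eps_*$ be given by Proposition~\ref{p:front}. The good time $s$ from $(ii)$ satisfies $b_n/8\le n-1-s\le b_n/2$. Therefore
$$
\iint\big(f(n-1)-e^{2b_n}\big)_+\le e^{-Ab_n/8}\le(K_{n-1}\xi_{n-1})^{-\theta_1}.
$$
Lemma~\ref{l:DG} gives $M_n\le Ce^{2b_n}$. By \eqref{K},
$$
K_{n+1}\le\tfrac34e^{C_1b_n}+e^{C_2b_n},
$$
where $C_2$ does not depend on $C_1$, $A$ or $\delta$. We choose $C_1\ge C_2+1$, and then $\delta$ so that $e^{-C_1\delta}\ge7/8$. Since $b_n\ge8$, the right-hand side is at most $\frac78e^{C_1b_n}\le e^{C_1b_{n+1}}$.
\end{proof}

\begin{corollary}\label{c:quiet}
Let $K_*=e^{C_1r_0}$. For all $R,\eps>0$ there are $t_1\in\N$ and $\eta>0$ such that, if $K_0\le R$ and $\xi_n\le2+\eta$ for $0\le n<t_1$, then $K_{t_1}\le K_*$ and $\|f(t_1)-\cM\|_1\le\eps$.
\end{corollary}

\begin{proof}
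By \eqref{E2}, the energy stays below a constant that depends only on $R$. Apply Proposition~\ref{p:relax} on each window of length $t_0$. Then all integers in $[t_0,t_1]$ are $\min(\eps,\eps_*)$-good up to time $t_1$. Proposition~\ref{p:path} applies with $r=r_0$ and $t=t_1$, provided $t_1$ is large.
\end{proof}

\section{Invariant measure}\label{s:inv}

\subsection{Repeated attempts}
We shall use the following renewal argument three times.

\begin{lemma}\label{l:renew}
Let $U_n\ge1$ be adapted to a filtration $(\cG_n)_{n\in\N}$, and assume that
\begin{equation}\label{drift}
\E[U_{k+n}\,|\,\cG_k]\le C_0\big(1+e^{-c_0n}U_k^{C_0}\big)\qquad(k,n\ge0).
\end{equation}
Assume that at any time $k$ with $U_k\le4C_0$ one can start an attempt, which fails at a stopping time $\sigma\in(k,\infty]$ such that
$$
\PP(\sigma=\infty\,|\,\cG_k)\ge p>0,\qquad\PP(k+n\le\sigma<\infty\,|\,\cG_k)\le C'e^{-c'n}.
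$$
An attempt may prescribe how the process is continued, provided \eqref{drift} remains true. Then attempts can be scheduled so that the starting time $\tau_*$ of the first one that never fails satisfies $\PP(\tau_*\ge n\,|\,\cG_0)\le Ce^{-cn}U_0$. Here $C,c$ depend only on the constants above.
\end{lemma}

\begin{proof}
Put $\sigma_0=0$ and $\tau_i=\sigma_{i-1}+1+\lceil(C_0/c_0)\log U_{\sigma_{i-1}}\rceil$. Given $\cG_{\sigma_{i-1}}$, the mean of $U_{\tau_i}$ is at most $2C_0$, so $U_{\tau_i}\le4C_0$ with probability at least $1/2$. In that case start an attempt and let $\sigma_i$ be its failure time. Otherwise put $\sigma_i=\tau_i$.

Given $\cG_{\sigma_{i-1}}$, the increment $\zeta_i=\tau_{i+1}-\tau_i$ is infinite with probability at least $p/2$. For small $c$ we have $e^{c\zeta_i}\le Ce^{c(\sigma_i-\tau_i)}U_{\sigma_i}^{1/2}$. Sum over the values of $\sigma_i-\tau_i$, using the Cauchy-Schwarz inequality and \eqref{drift}. This shows that $e^{c\zeta_i}\mathbf 1_{\zeta_i<\infty}$ has bounded conditional mean. By H\"older's inequality, this mean is at most $1-p/4$ if $c$ is decreased. Summing a geometric series gives $\E[e^{c\tau_*}|\cG_0]\le(4/p)e^{c\tau_1}\le CU_0$.
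\end{proof}

\subsection{Proof of existence}
We prove Theorem~\ref{t:bound}.

\emph{Good times are frequent.} By \eqref{E2}, $U_n=\cE_n$ satisfies \eqref{drift}. Let $t_0,\eta$ be given by Proposition~\ref{p:relax} for $R=4C_0$ and $\eps=\eps_*$. An attempt started at time $k$ requires $\xi_n\le2+\eta$ for $k\le n<k+t_0$, and then $\xi_{k+t_0+j}\le N_0e^j$ for all $j\ge0$. It fails as soon as one of these conditions is violated. If it never fails, $k+t_0$ is $\eps_*$-good up to every later time. By Lemma~\ref{l:renew},
\begin{equation}\label{frequent}
\PP\big([k,k+n]\text{ contains no such good time}\big)\le Ce^{-cn}\,\E\,\cE_k.
\end{equation}

\emph{Moment bound.} Let $t\ge C_3\log K_0$ be an integer, with $C_3$ large. Then $\log K_0\le\delta t$, and $\E\,\cE_k\le C$ for $k\ge\delta t/2$ by \eqref{E2}. Let $r\in[r_0,t/4]$. The intervals in Proposition~\ref{p:path} lie in $[\delta t/2,t]$. By \eqref{frequent} and the moments of $\xi_0$, the probability that $(i)$ or $(ii)$ fails is at most $C\sum_{n\le t}e^{-cb_n}\le Ce^{-cr}$. For $r>t/4$ we use \eqref{crude} instead. Altogether, $\PP(\log K_t>Cr)\le Ce^{-cr}$ for all $r\geq r_0$. So $\E K_t^\alpha\le C$ for small $\alpha$.

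For $t\le C_3\log K_0$, \eqref{crude} gives $\E K_t^\alpha\le CK_0^C\le Ce^{-t}K_0^{C+C_3}$. The second bound in \eqref{K} handles noninteger times, after decreasing $\alpha$. This proves \eqref{mainbound}. If $\nu$ is invariant, apply \eqref{mainbound} to $K^\alpha\wedge N$, integrate against $\nu$, and let $t\to\infty$ and then $N\to\infty$. This gives $\int K^\alpha\dd\nu\le C$.

\emph{Existence.} The sets $X_R=\{K\le R\}$ are compact for the weak topology of probability measures. On $X$, this topology has the same Borel sets as the $L^1$ topology. For a fixed noise, the map $f_{\rm in}\mapsto f(t)$ is weakly continuous on $X_R$. Indeed, by \eqref{K} the densities $\rho$ are bounded in $L^\infty$ and Lipschitz in time with values in $W^{-1,\infty}$. So the fields are compact in $C_tL^2_x$, weak limits of solutions are solutions, and uniqueness applies.

Thus, for $\Psi$ bounded and weakly continuous, $f_{\rm in}\mapsto\E\Psi(f(t))$ is bounded and weakly continuous on each $X_R$. By \eqref{mainbound}, the time averages of the law of a solution give mass at least $1-CR^{-\alpha}$ to $X_R$. The Krylov-Bogoliubov argument shows that their limit points are invariant.\qed

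\subsection{Proof of the mixing property}
We first show that the linear flow in the random field of a solution forgets its datum.

\begin{lemma}\label{l:forget}
Let $S$ be the linear flow in the field of the solution $f$ with datum $f_{\rm in}$. There are $C,c_2>0$ such that, for all $f'_{\rm in}\in X$ and $n\in\N$,
$$
\E\|f(n)-S(n,0)f'_{\rm in}\|_1\le Ce^{-c_2n}\big(K(f_{\rm in})+K(f'_{\rm in})\big).
$$
\end{lemma}

\begin{proof}
Consider two particles that, given the noise, both follow \eqref{SDE}, with initial laws $f_{\rm in}$ and $f'_{\rm in}$. Let $v_n,v_n'$ be their velocities at time $n$. By \eqref{friction} and \eqref{K}, the mean of $|v_{n+1}|^2$ given the noise and the past is at most $e^{-1}|v_n|^2+(K_n\xi_n)^C$. With \eqref{mainbound}, this shows that $U_n=K_n^{\alpha'}+|v_n|^{2\alpha'}+|v_n'|^{2\alpha'}$ satisfies \eqref{drift} for small $\alpha'>0$, however the particles are coupled.

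An attempt at time $k$ couples the next transitions maximally. It succeeds if the particles meet at time $k+1$, after which they move together. By Lemma~\ref{l:doeblin} and $\PP(\xi_k\le3)>0$, the probability of success is bounded below. The left-hand side is at most twice the probability that the particles have not met by time $n$. We conclude by Lemma~\ref{l:renew}.
\end{proof}

We now prove Theorem~\ref{t:mix}. We couple two solutions $f,f'$, with noises $\omega,\omega'$, one unit interval at a time. On each interval, each noise will have the correct law given the joint past. By \eqref{mainbound}, $U_n=K(f(n))^\alpha+K(f'(n))^\alpha$ then satisfies \eqref{drift}. Outside the attempts we use the same noise increments. Set
$$
\eta_1=\frac1{16(q+1)},\qquad\gamma=\frac{c_2\eta_1}4,\qquad\gamma_1=4\eta_1\gamma,\qquad d_n=e^{-\gamma n},
$$
and let $n_0$ be a large integer, depending on $K_*$, to be fixed below.

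\emph{First stage of an attempt.} We use the same noise during the time $t_1$ of Corollary~\ref{c:quiet}, and the attempt fails unless this noise is as small as required there. We label the end of this stage as time $n_0$. By \eqref{hel} and a suitable choice of $\eps$, we then have
\begin{equation}\label{start}
K(f(n_0)),\,K(f'(n_0))\le K_*,\qquad\hel(f(n_0),f'(n_0))\le\tfrac12d_{3n_0}.
\end{equation}
This stage succeeds with a fixed positive probability. It matters here that $K_*$ does not depend on $\eps$.

\emph{Second stage.} Let $n\ge n_0$, and let $\Pi_n$ be the Fourier projection on $|k|\le e^{\gamma_1n}$. Let $\|H\|_{\mathcal H}$ be the smallest $\ell^2$ norm of coefficients such that $H=\lambda\sum_jc_jF_j$. On $[n,n+1]$, let $\tilde f$ be the solution of \eqref{VPFP} with datum $f'(n)$ and noise $\tilde\omega=\omega+\int_n^\cdot H$, where
$$
H=\Pi_n(E_f-E_{\tilde f})
$$
until the first time at which $\|H\|_{\mathcal H}\ge d_n^{1/2}$, and $H=0$ afterwards. The iteration used for Theorem~\ref{t:cauchy} solves this feedback equation locally, and Proposition~\ref{p:K}, applied with the noise $\tilde\omega$, prevents blow-up.

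By Girsanov's theorem and Pinsker's inequality, the laws of the increments of $\tilde\omega$ and $\omega$ on $[n,n+1]$ are within $d_n^{1/2}$ in total variation. So we can choose increments $\omega'$ with the correct law that differ from those of $\tilde\omega$ with probability at most $d_n^{1/2}$. We drive $f'$ by $\omega'$.

Let $S$ be the linear flow in the field and noise of $f$, and let $s_n=\max(n_0,\lfloor(1-\eta_1)n\rfloor)$. The attempt fails at time $n+1$ unless
\begin{itemize}
\item[$(a)$] the increments of $\omega'$ and $\tilde\omega$ agree on $[n,n+1]$;
\item[$(b)$] $K(f)+K(f')\le e^{\gamma_1n/2}$ on $[n,n+1]$;
\item[$(c)$] $\hel\big(f(n+1),S(n+1,s_n)f'(s_n)\big)\le\frac12d_{n+1}$.
\end{itemize}

\emph{Probability of failure.} Condition $(a)$ fails with probability at most $d_n^{1/2}$. By \eqref{mainbound}, \eqref{K} and \eqref{start}, condition $(b)$ fails with probability at most $Ce^{-cn}$, with constants independent of $n_0$. If $s_n=n_0$, then $n+1\le3n_0$, and $(c)$ follows from \eqref{start} and Lemma~\ref{l:stab}. If $s_n>n_0$, we apply Lemma~\ref{l:forget} from time $s_n$, on the event that the attempt has not failed by then. With \eqref{hel} and Markov's inequality, $(c)$ fails with probability at most
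$$
Cd_{n+1}^{-2}\,e^{-c_2\eta_1n}e^{\gamma_1n/2}\le Ce^{-\gamma n}.
$$
So the second stage fails at time $n+1$ with probability at most $Ce^{-cn}$. For large $n_0$ these bounds have sum at most $1/2$. The hypotheses of Lemma~\ref{l:renew} are satisfied.

\emph{Contraction.} Suppose that the attempt has not failed by time $n+1$. We show by induction that the control is never switched off, that $\hel(f,f')\le2d_n$ on $[n,n+1]$, and that $\hel(f(n+1),f'(n+1))\le d_{n+1}$. At the beginning of the interval, $\hel\le d_n$ by \eqref{start} or by the previous step.

By $(a)$ we have $f'=\tilde f$. As long as the control is on, $f'$ solves \eqref{lin} with the noise $\omega$ and the field $E_f-(\mathrm{Id}-\Pi_n)(E_f-E_{f'})$. By \eqref{hel} and $(b)$,
$$
\|\rho_{f'}\|_\infty^{1/2}\,\|(\mathrm{Id}-\Pi_n)(E_f-E_{f'})\|_2\le Ce^{-\gamma_1n/2}\,\hel(f,f').
$$
For large $n_0$, Lemma~\ref{l:stab} therefore gives $\hel(f,f')\le2d_n$. Then \eqref{H2} gives
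$$
\|H\|_{\mathcal H}\le Ce^{(q+1/4)\gamma_1n}d_n\le Cd_n^{3/4}<d_n^{1/2}.
$$
By continuity, the control stays on during the whole interval. Applying Lemma~\ref{l:stab} on $[s_n,n+1]$, we obtain
$$
\hel\big(f'(n+1),S(n+1,s_n)f'(s_n)\big)\le C\Big(\sum_{k\ge s_n}e^{-\gamma_1k}d_k^2\Big)^{1/2}\le Ce^{-\gamma(1+2\eta_1)(1-\eta_1)n}.
$$
Since $(1+2\eta_1)(1-\eta_1)>1$, this is at most $\frac12d_{n+1}$ for large $n_0$. Together with $(c)$, this closes the induction.

\emph{Conclusion.} Let $\tau_*$ be the starting time of the successful attempt. We have shown that $\|f(t)-f'(t)\|_1\le Ce^{-\gamma(t-\tau_*)}$ for $t\ge\tau_*$. This distance never exceeds $2$, so Lemma~\ref{l:renew} gives
$$
\E\|f(t)-f'(t)\|_1\le Ce^{-\kappa t}\big(K(f_{\rm in})^\alpha+K(f'_{\rm in})^\alpha\big).
$$
This bounds $|\E\Psi(f(t))-\E\Psi(f'(t))|$ for every $1$-Lipschitz $\Psi$. Integrate in $f'_{\rm in}$ against an invariant measure $\nu$, and use $\int K^\alpha\dd\nu\le C$. This gives the estimate of Theorem~\ref{t:mix} for every invariant $\nu$, and hence uniqueness.\qed

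\appendix
\section{The Vlasov-Fokker-Planck operator in a given field}\label{app}

\begin{proof}[Proof of Lemma~\ref{l:barrier}]
Let $\varrho(t)=\int_0^t(1+\|\Phi\|_\infty+\|E\|_\infty)\le CD$ and $r=|u|-\varrho(t)$. Put
$$
\Upsilon=\big(K(k(0))+e^4m^mM\big)e^{-t}r^{-m}.
$$
By \eqref{friction}, in the region $r\ge m$,
$$
\frac{\cL\Upsilon}\Upsilon\ge-4+\frac{3m|u|}{4r}-\frac{m(m+1)}{r^2}\ge0.
$$
We have $k\le e^3M$ everywhere, so $k\le\Upsilon$ on $\{r=m\}$. The same inequality holds at $t=0$. By comparison, $k\le\Upsilon$ on $\{r\ge m\}$. If $|u|\ge CD$ with $C$ large, then $r\geq m$ and $(\br u/r)^m\le e/2$. For smaller $|u|$ we use $k\le e^3M$. Both estimates follow, since $|Z|\le1$ and $Z$ vanishes at integer times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:stab}]
Let $k''$ solve \eqref{lin} in the field $E$ from the datum $k'(s)$. Markov kernels do not increase $\hel$, so $\hel(k(t),k''(t))\le\hel(k(s),k'(s))$. Moreover $\hel(k'(t),k''(t))^2$ is at most the entropy of $k'(t)$ relative to $k''(t)$. By Girsanov's theorem for \eqref{SDE}, this entropy is at most $\frac14\int_s^t\int\rho_{k'}|E-E'|^2$.
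\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:doeblin}]
Let $(x_t,u_t)$ solve \eqref{SDE} from the first point. Let $(y,z)$ start from the difference of the two points and solve
$$
\dot y=z+Z(t,x_t+y)-Z(t,x_t),\qquad\dot z=-\frac{6y}{(1-t)^2}-\frac{4z}{1-t}.
$$
In the variables $\bar y=y/(1-t)$ and $s=-\log(1-t)$, this system reads
$$
\frac{\dd\bar y}{\dd s}=\bar y+z+O(e^{-s}|\bar y|),\qquad\frac{\dd z}{\dd s}=-6\bar y-4z.
$$
The constant-coefficient part has eigenvalues $-1$ and $-2$, and the perturbation is integrable. Hence $|\bar y|+|z|\le C(R)(1-t)$, and $\dot z$ is bounded.

The process $(x_t+y,u_t+z)$ starts from the second point and meets $(x_t,u_t)$ at time $1$. It solves \eqref{SDE} with an additional adapted drift in the velocity equation, bounded by $C(R)\br{u_t}$. By Girsanov's theorem, the relative entropy $H$ of the two laws at time $1$ is at most $C(R)$. By Jensen's inequality, their Hellinger affinity is at least $e^{-H/2}$. By the Cauchy-Schwarz inequality, their common mass is then at least $\frac12e^{-H}$.
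\end{proof}

\end{document}
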